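\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{construction}[theorem]{Construction}

\newcommand{\Prism}{\mathbf{\Delta}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\BdR}{\mathbb{B}_{\mathrm{dR}}}
\newcommand{\Van}{\mathrm{Vect}^{\mathrm{an},\varphi}}
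\newcommand{\Loc}{\mathrm{Loc}}
\newcommand{\crys}{\mathrm{crys}}
\newcommand{\perf}{\mathrm{perf}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\Frob}{\mathrm{Frob}}
\newcommand{\Spec}{\mathrm{Spec}}
\newcommand{\Spf}{\mathrm{Spf}}
\newcommand{\Spa}{\mathrm{Spa}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title{Prismatic $F$-crystals on singular formal schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that analytic prismatic $F$-crystals on any normal formal model of a smooth rigid space over a $p$-adic field are equivalent to crystalline $\Z_p$-local systems. This follows from a classification of analytic $F$-crystals that holds over every bounded prism, and hence on every $p$-adic formal scheme. The equivalence fails for a normal formal scheme whose generic fibre has a single quotient singularity.
\end{abstract}

\maketitle
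\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Throughout, $K/\Q_p$ is a complete discretely valued extension whose residue field $k$ is perfect. We put $\cO_0=W(k)$ and $K_0=\cO_0[1/p]$. A $p$-adic formal scheme over $\cO_K$ is \emph{admissible} if it is flat and locally topologically of finite type.

\subsection{The main theorem}

Bhatt and Scholze \cite{BS2} identified lattices in crystalline $G_K$-representations with prismatic $F$-crystals on $\Spf(\cO_K)$. Both sides make sense for any admissible formal scheme $X$. A $\Z_p$-local system on $X_\eta$ is \emph{crystalline} if it is associated, in the sense of Faltings, with a convergent $F$-isocrystal on $X_k$ (Definition~\ref{CrysDef}). We write $\Loc^{\crys}_{\Z_p}(X)$ for the category of these. On the prismatic side, one uses the following notion.

\begin{definition}[Analytic prismatic $F$-crystals, \cite{GR}]
An \emph{analytic $F$-crystal} over a bounded prism $(A,I)$ is a vector bundle $\cM$ on $\Spec(A)-V(p,I)$ with an isomorphism $\varphi^*\cM[1/I]\simeq\cM[1/I]$. These form a category $\Van(A)$. We put $\Van(X_\Prism)=\lim_{(A,I)\in X_\Prism}\Van(A)$, where $X_\Prism$ is the absolute prismatic site.
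\end{definition}

For $X=\Spf(\cO_K)$, these are the usual prismatic $F$-crystals \cite[\S3]{GR}. In general, \cite[Corollary 3.8]{BS2} provides an \'etale realization $T:\Van(X_\Prism)\to\Loc_{\Z_p}(X_\eta)$. The theorem of Bhatt--Scholze has been extended to smooth $X$ in \cite{DLMS,GR}, and recently to regular $X$ in \cite{Guo}. We show that it holds for all normal models of smooth rigid spaces.

\begin{theorem}[Theorem~\ref{Main}]\label{MainIntro}
Let $X$ be an admissible formal scheme with smooth generic fibre. Then the essential image of $T$ is $\Loc^{\crys}_{\Z_p}(X)$. If $X$ is normal, then
\[ T:\Van(X_\Prism)\longrightarrow\Loc^{\crys}_{\Z_p}(X) \]
is an equivalence.
\end{theorem}

Normality cannot be dropped (Example~\ref{NonNormal}), but without it we still describe $\Van(X_\Prism)$ by filtered convergent $F$-isocrystals. In the theorem, $X$ need not be quasi-syntomic, so the covers of $X_\Prism$ used in earlier proofs are not available. Instead, we classify analytic $F$-crystals one prism at a time, and this part requires no hypothesis on $X$.

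To state the classification, let $\cD=\cO_\Prism\la I/p\ra[1/p]$. An $F$-crystal $M$ over $\cD$ gives a vector bundle $\cE(M)$ on the Fargues--Fontaine curve of each perfectoid space over $X_\eta$. A \emph{$\Z_p$-structure} on $M$ is a $\Z_p$-local system $L$ on $X_\eta$ with an isomorphism $L\otimes\cO\simeq\cE(M)$. By \cite[Corollary II.2.20]{FS}, this means that $\cE(M)$ is pointwise semistable of slope $0$, and that we have chosen a lattice in the corresponding $\Q_p$-local system.

\begin{theorem}[Corollaries~\ref{AnyX} and~\ref{Triples}]\label{AnyIntro}
For every $p$-adic formal scheme $X$, the category $\Van(X_\Prism)$ is equivalent to the category of $F$-crystals over $\cD$ with a $\Z_p$-structure. If $X$ is admissible, or is $\Z_p$-flat and quasi-syntomic, then an $F$-crystal over $\cD$ is the same as an $F$-isocrystal $E$ on $X_{p=0}$ with a $\BdR^+$-lattice in $E\otimes\BdR$ on $X_\Prism$.
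\end{theorem}

It is natural to hope that Theorem~\ref{MainIntro} holds for all normal $X$. This is false.

\begin{theorem}[Theorem~\ref{Counter}]
On the normal formal scheme $X=\Spf\,\Z_p\la a^3,a^2b,ab^2,b^3\ra$, there is a crystalline local system of rank $4$ that is not in the essential image of $T$.
\end{theorem}

For singular $X_\eta$, we have only Theorem~\ref{AnyIntro}. In that case we do not describe the $\BdR^+$-lattices by filtrations, and we do not know whether normality of $X$ makes $T$ fully faithful.

The proof has three main steps. In \S\ref{sec:local}, we show that extending an $F$-crystal from the open disc over a prism across $\{p=0\}$ is a problem that depends only on the perfection of the prism. In \S\ref{sec:isoc}, we find convergent $F$-isocrystals on the prismatic site. In \S\ref{sec:lattice}, we show that $\BdR^+$-lattices on $X_\Prism$ are determined on perfect prisms when $X_\eta$ is smooth. In the last two steps, fibre products of prisms over rings of Witt vectors take the place of prismatic envelopes.

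\subsection{Relation to earlier work}

The smooth case of Theorem~\ref{MainIntro} is due to Du--Liu--Moon--Shimizu \cite{DLMS} and Guo--Reinecke \cite{GR}. The closest result is that of Guo \cite[Corollary 6.27]{Guo}, who treats regular $X$, in the language of reflexive $F$-crystals, using covers by regular prisms. He also proves purity and a pointwise criterion for crystallinity, which we do not address. Pentland \cite{Pen} describes perfect $F$-gauges up to isogeny by filtered $F$-isocrystals when $X$ is smooth and proper. For shtukas, which only see perfect prisms, full faithfulness over normal bases is due to Pappas--Rapoport \cite[\S2.7]{PR}.

Over a Breuil--Kisin prism, the result of \S\ref{sec:local} is essentially Kisin's \cite{Kis}. Over transversal prisms, its full faithfulness part was proved for vector bundles up to isogeny by Pham \cite{Ph}, following Du--Liu \cite{DL}; like them, we do not need the Beilinson fibre sequence. Lemmas~\ref{Contract} and~\ref{Basis} adapt arguments of Kedlaya \cite[\S1.2]{Ked} and Kedlaya--Liu \cite[\S7.1]{KL} for Robba rings, and Lemma~\ref{Glue} is in \cite{KedAinf} for perfect prisms. The passage between lattices and $F$-crystals over $\cD$ follows \cite{GL} and \cite[\S6.2]{BS2}. The Hodge--Tate points of \S\ref{sec:lattice} are a version in coordinates of points of the Hodge--Tate stack of Bhatt--Lurie \cite{BL}.

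\section{Analytic $F$-crystals over a bounded prism}\label{sec:local}

This section proves the first half of Theorem~\ref{AnyIntro}. In \S\ref{ss:discs}, we cover the punctured spectrum of a prism by a disc and a neighbourhood of $\{p=0\}$. We study Frobenius modules on that neighbourhood in \S\ref{ss:boundary}, and we glue in \S\ref{ss:localproof}. Completeness is always meant in the derived sense. The categories of bundles that we attach to a prism satisfy flat descent by \cite[Theorem 2.2]{BS2}, so in the whole paper we may work with prisms whose ideal $I=(d)$ is principal.

\begin{notation}
For a bounded prism $A$, put $A\la I/p\ra=A\la x\ra/(px-d)$ and $\cD(A)=A\la I/p\ra[1/p]$. A map from $A$ to a $p$-complete ring $B$ that carries $I$ into $pB$ extends canonically to $\cD(A)\to B[1/p]$, since two choices for the image of $x$ differ by $p$-torsion. In particular, $\varphi$ extends to $\cD(A)$. An \emph{$F$-crystal over $\cD(A)$} is a finite projective module $M$ with an isomorphism $\varphi^*M[1/d]\simeq M[1/d]$. We also put $\BdR^+(A)=A[1/p]^\wedge_I$ and $\BdR(A)=\BdR^+(A)[1/d]$.

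In this section, $A'$ is the perfection of $A$, and $A_\eta$ is the perfectoid generic fibre of $\Spf(A'/I)$. By \cite[Remark 6.6]{BS2}, $M$ spreads out to $\Spa(A')-\{p=0\}$. It is $\varphi$-equivariant near $\{p=0\}$, and so defines a vector bundle $\cE(M)$ on the Fargues--Fontaine curve of $A_\eta$. A $\Z_p$-structure on $M$ is a $\Z_p$-local system $L$ on $A_\eta$ with an isomorphism $L\otimes\cO\simeq\cE(M)$.
\end{notation}

\begin{theorem}[The local classification]\label{Local}
For every bounded prism $A$, the functor $\cM\mapsto(\cM|_{\cD(A)},T(\cM))$ is an equivalence from $\Van(A)$ to the category of $F$-crystals over $\cD(A)$ with a $\Z_p$-structure. It is compatible with tensor products and base change.
\end{theorem}

\subsection{Discs and annuli over a prism}\label{ss:discs}

Until \S\ref{ss:localproof}, we assume that $A$ lies over the Breuil--Kisin prism $(\Z_p[[u]],(u-p))$. Thus $\varphi(u)=u^p$ and $d=u-p$. Put $U=\Spec(A)-V(p,u)$.

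\begin{construction}
For powers $m\le m'$ of $p$, consider the subrings
\[ D_m=\Z[u,u^m/p],\qquad N_m=\Z[u,p/u^m],\qquad C_{m,m'}=\Z[u,p/u^m,u^{m'}/p] \]
of $\Q[u^{\pm1}]$. Comparing coefficients of each $u^i$ gives an exact sequence
\begin{equation}\label{MV}
0\to\Z[u]\to D_{m'}\oplus N_m\to C_{m,m'}\to0 .
\end{equation}
For a $\Z[u]$-module $\Sigma$, let $A\la\Sigma\ra$ be the $(p,u)$-completion of $A\otimes^L_{\Z[u]}\Sigma$. Define animated rings
\[ \cD_m=A\la D_m\ra[1/p],\qquad \cN_m=A\la N_m\ra[1/u],\qquad \cC_{m,m'}=A\la C_{m,m'}\ra[1/p]=A\la C_{m,m'}\ra[1/u]. \]
Thus $\cD_1=\cD(A)$. An element is \emph{integral} if it comes from the ring before localization. Frobenius acts on this system of rings, multiplying the indices by $p$. For $m\ge p$, the element $d=u(1-p/u)$ is a unit in $\cN_m$. A prime, as in $\cN'_m$, indicates the same construction for $A'$.
\end{construction}

The rings $\cN_m$ and $\cC_{m,m'}$ need not be discrete or Hausdorff. For this reason, we use derived Nakayama in place of convergence arguments. Recall that finite projective modules over an animated ring, and maps between them up to homotopy, depend only on $\pi_0$.

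\begin{lemma}[Gluing]\label{Glue}
The functor $D_{\perf}(U)\to D_{\perf}(\cD_{m'})\times_{D_{\perf}(\cC_{m,m'})}D_{\perf}(\cN_m)$ is fully faithful, and it is an equivalence on vector bundles. The spectra of $\pi_0\cD_{m'}$ and $\pi_0\cN_m$ jointly surject onto $U$.
\end{lemma}

\begin{proof}
We omit the indices. By \eqref{MV}, there is a fibre sequence $A\to A\la D\ra\oplus A\la N\ra\to A\la C\ra$. Tensoring it with the residue field of a point of $U$ proves the last claim. Applying $R\Gamma(U,-)$ proves full faithfulness, because $\cO_U$ generates $D_{\perf}(U)$ as a thick subcategory.

Let $M=(M_1,M_2)$ be a vector bundle in the fibre product, and let $e_i$ be a column of generators of $\pi_0M_i$. Over $\pi_0\cC$, write $e_1=Ge_2$ and $e_2=G'e_1$. As $C\subset N[1/p]$, we can approximate $G$ arbitrarily well by matrices over $\pi_0\cN[1/p]$. Hence $(1+pZ)e_1$ comes from $M_2[1/p]$ for some matrix $Z$ over $\pi_0A\la C\ra$. The map $(H_1,H_2)\mapsto H_1-H_2(1+pZ)$, from matrices over $\pi_0A\la D\ra\times\pi_0A\la N\ra$ to matrices over $\pi_0A\la C\ra$, is surjective modulo $p$, hence surjective. A preimage of $Z$ satisfies $(1+pH_2)(1+pZ)=1+pH_1$. So for $j\gg0$ the generators $p^j(1+pH_1)e_1$ of $M_1$ extend to sections of $M$. Since $C\subset D[1/u]$, the same argument gives sections that generate $M_2$.

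Thus $M$ is a quotient of some $\cO^{n_0}$. The kernel is a vector bundle, so it is a quotient of some $\cO^{n_1}$ by a vector bundle $M''$. Now $\mathrm{Ext}^2(M,M'')=0$, as $R\mathrm{Hom}(M,M'')$ is the fibre of a map of connective complexes. So $M$ is a retract of the cone of $\cO^{n_1}\to\cO^{n_0}$, and therefore comes from $D_{\perf}(U)$. This complex has all its fibres in degree $0$, so it is a vector bundle.
\end{proof}

\begin{lemma}[Continuation to larger discs, cf.\ {\cite[Remark 6.6]{BS2}}]\label{Discs}
The ring $\cD_m$ is discrete, $d$ is a nonzerodivisor in it, and its $d$-adic completion is $\BdR^+(A)$. Restriction of $F$-crystals from $\cD_m$ to $\cD_1$ is an equivalence.
\end{lemma}

\begin{proof}
After a translation of $x$, the ring $A\la D_m\ra$ is the derived quotient of $A\la x\ra$ by $px-d^m$. This element is a nonzerodivisor, because $A\la x\ra\subset A[[x]]$ for bounded $A$. The map $\Z[u]/d\to D_m/d$ is injective with cokernel killed by $p$, so $\cD_m/^Ld=(A/d)[1/p]$. This proves the first sentence. The inverse to restriction from $\cD_{pm}$ to $\cD_m$ pulls $M$ back along $\varphi:\cD_m\to\cD_{pm}$ and then modifies it along $d$, by Beauville--Laszlo gluing, so that its $d$-adic completion is that of $M$.
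\end{proof}

\subsection{Frobenius modules at the boundary}\label{ss:boundary}

From now on $m\ge p$. A \emph{$\varphi$-module of level $m$} over $A$ is a finite projective $\cN_m$-module $P$ with an isomorphism $\varphi^*P\simeq P\otimes\cN_{pm}$. Restriction raises the level. Put
\[ R\Gamma_{\cN}(P)=\mathrm{fib}\big(P\xrightarrow{1-\varphi}P\otimes\cN_{pm}\big),\qquad
R\Gamma_{\cC}(P)=\mathrm{fib}\big(P\otimes\cC_{m,pm}\xrightarrow{1-\varphi}P\otimes\cC_{pm,pm}\big). \]
Every $P$ is a summand of a $\varphi$-module that is free as a module (cf.\ \cite[\S5.2]{EG}). Indeed, if $P\oplus P_1=P_2$ is free, then $P^c=P_2\oplus P_1$ satisfies $P^c\simeq\varphi^*P\oplus\varphi^*P_1\oplus P_1\simeq\varphi^*P^c$ over $\cN_{pm}$, and $P\oplus P^c$ is free.

\begin{example}[Perfect prisms]\label{Perfect}
Let $A=W(S)$ be perfect, so that $u=[\varpi]$. Replacing $S$ by the integral closure of its image in $S[1/\varpi]$ changes $A$ only by modules killed by $u$. So $\cN_m$ and $\cC_{m,m'}$ are the usual Banach rings of functions on rational subsets of $\Spa(A)$. Frobenius identifies the different levels, and $\varphi$-modules are equivalent to $\Z_p$-local systems on $A_\eta$ by \cite[Theorem 8.5.3]{KL}. Together with Lemmas~\ref{Glue} and~\ref{Discs}, this proves Theorem~\ref{Local} for perfect $A$. By base change to $A'$, it also defines the functor of that theorem for general $A$.
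\end{example}

\begin{lemma}[Contraction on polar parts]\label{Contract}
Let $\Phi$ be an $r\times r$ matrix over $\cN_{pm}$ such that $u^a\Phi$ is integral, where $a<m$.
\begin{enumerate}
\item The map of cones $1-\Phi\varphi:(\cC_{m,pm}/\cN_m[1/p])^r\to(\cC_{pm,pm}/\cN_{pm}[1/p])^r$ is an isomorphism.
\item If $A$ is perfect, then every integral $v\in\cC_{m,pm}^r$ with $v=\Phi\varphi(v)$ lies in $\cN_m^r$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{MV}, both $C_{m,pm}/N_m$ and $C_{pm,pm}/N_{pm}$ are equal to
\[ Q=D_{pm}/\Z[u]=\bigoplus_{i\ge pm}\big(p^{-\lfloor i/pm\rfloor}\Z/\Z\big)u^i . \]
On $Q$ we have $\varphi=u^{a+1}\psi$, where $\psi(cu^i)=cu^{pi-a-1}$. This $\varphi$-semilinear map is well defined because $pi-a-1\ge i$. So on $H=\pi_jA\la Q\ra^r$ the operator $\Phi\varphi$ has an integral model $\Theta=u\Theta_0$, where $\Theta_0$ is additive and $\Theta_0(uh)=u^p\Theta_0(h)$.

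Since $H$ is $u$-complete, it is the derived limit of the complexes $H\xrightarrow{u^n}H$. On these complexes $\Theta$ acts compatibly, by $u^{n(p-1)}\Theta$ in degree $-1$ and by $\Theta$ in degree $0$. The action is zero on $H[u^n]$ and nilpotent on $H/u^n$. Hence $1-\Theta$ is bijective on $H$. Inverting $pu$ gives (1): as $Q$ is $u$-torsionfree and $p$ kills $Q/u$, we have $A\la Q\ra[1/pu]=A\la Q\ra[1/p]$.

For (2), we may assume by Example~\ref{Perfect} that $(p,u)$ is a regular sequence in $A$. Then $A\la Q\ra/^Lu$ is discrete, so $A\la Q\ra$ is discrete and $u$-torsionfree. The class of $v$ in $A\la Q\ra^r$ is therefore fixed by $\Theta$, and so vanishes.
\end{proof}

\begin{proposition}\label{Square}
Let $P$ be a $\varphi$-module over $A$, with base change $P'$ to $A'$. After raising the level,
\[ R\Gamma_{\cN}(P)\simeq R\Gamma_{\cC}(P)\times_{R\Gamma_{\cC'}(P')}R\Gamma_{\cN'}(P'). \]
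The level need not be raised if $P$ is free with a Frobenius matrix as in Lemma~\ref{Contract}.
\end{proposition}

\begin{proof}
We may assume that $P$ is free. Raising the level does not change $a$, so Lemma~\ref{Contract} gives $R\Gamma_{\cN}(P)[1/p]\simeq R\Gamma_{\cC}(P)$, and likewise for $P'$. It remains to show that $R\Gamma_{\cN}(P)\to R\Gamma_{\cN'}(P')$ is an isomorphism modulo $p$. We have $\cN_m/^Lp=(A/^Lp)[1/u]$. Frobenius kills $\pi_1(A/^Lp)=A[p]$ by \cite[Lemma 2.28]{BS1}. So $R\Gamma_{\cN}(P)/^Lp$ is the fibre of $1-\varphi$ on an \'etale $\varphi$-module over $(A/p)[1/u]$. By \cite[Proposition 3.6]{BS2}, this does not change when $A/p$ is replaced by its completed perfection $A'/p$.
\end{proof}

\begin{lemma}[Removing a small polar part]\label{Basis}
Let $\Phi_0\in\mathrm{GL}_r(\pi_0\cN_{pm})$ be such that $u^a\Phi_0^{\pm1}$ are integral, where $2a<m$. Let $Z$ be a matrix over $\pi_0A\la C_{pm,pm}\ra$. Then there are $G\in1+pM_r(A\la D_{pm}\ra)$ and $H\in1+pM_r(\pi_0A\la N_{pm}\ra)$ with
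\[ G^{-1}(1+pZ)\Phi_0\,\varphi(G)=H\Phi_0 . \]
\end{lemma}

\begin{proof}
Let $B^+$, $B^-$, $B$ be the rings of $r\times r$ matrices over $A\la D_{pm}\ra$, $\pi_0A\la N_{pm}\ra$, $\pi_0A\la C_{pm,pm}\ra$. Put $y=u^{pm}/p$. Then $B=yB^++B^-$ and $\varphi(y)=u^{(p-1)pm}y$. Lift $u^a\Phi_0^{\pm1}$ to $\Phi_\pm\in B^-$, and define $\sigma:B^+\to B$ by
\[ \sigma(g)=u^{(p-1)pm-2a}\,y\,\Phi_+\varphi(g)\Phi_- . \]
After inverting $u$, this is $\Phi_0\varphi(yg)\Phi_0^{-1}$. Since $\sigma(u^iB^+)\subset u^{i+1}B$, the additive map $\lambda(g,h)=yg+h-\sigma(g)$ from $B^+\oplus B^-$ to $B$ is surjective modulo each power of $u$. As $u^{pm}\in pB$, it is surjective modulo $p$, hence surjective.

Introduce a variable $t$. The equation
\[ (1+tZ)(1+\sigma(g))=(1+yg)(1+h) \]
has a solution with $g\in tB^+[[t]]$ and $h\in tB^-[[t]]$, because its coefficient of $t^n$ prescribes $\lambda(g_n,h_n)$ in terms of earlier coefficients. For every $p$-complete abelian group $B$, we have $B[[t]]/(t-p)=B$, functorially in $B$. So we may set $t=p$, and take $G=1+yg$ and $H=1+h$.
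\end{proof}

\begin{proposition}[Descent of boundary models from the perfection]\label{Descend}
Let $M$ be an $F$-crystal over $\cD_1$, extended to all $\cD_m$. Let $P'$ be a $\varphi$-module over $A'$ with a $\varphi$-equivariant isomorphism $P'\otimes\cC'_{m,pm}\simeq M\otimes\cC'_{m,pm}$. After raising the level, there is a $\varphi$-module $P$ over $A$ with a $\varphi$-equivariant isomorphism $P\otimes\cC_{m,pm}\simeq M\otimes\cC_{m,pm}$ under which $P\otimes\cN'_m=P'$.
\end{proposition}

\begin{proof}
We first explain how to approximate. Let $\Sigma$ be $N_m$ or $C_{m,m'}$, and let $\Sigma_n=\varphi^{n*}\Sigma$ be the same ring with its indices multiplied by $p^n$. Then $A'\la\Sigma\ra$ is the completed colimit of the $A\la\Sigma_n\ra$ along $\varphi$. The colimit of the rings $B_n=\pi_0A\la\Sigma_n\ra$ is henselian along the element $u\in B_0$, and it agrees with $\pi_0A'\la\Sigma\ra$ modulo all powers of that element. This has the following consequences.
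\begin{itemize}
\item The union of the images of the $B_n[1/u]$ is dense in the Banach ring $A'\la\Sigma\ra[1/u]$.
\item An element that becomes integral there, or a map of finite projective modules that becomes invertible there, is already so at a finite stage.
\item Finite projective modules descend to a finite stage \cite[\S5.4]{GaR}.
\end{itemize}
Finally, data at stage $n$ become data at stage $0$, of level $p^nm$, when we apply $\varphi^n$ over $A'$. This does not change $M$ or $P'$, which are identified with their Frobenius pullbacks.

Choose a $\varphi$-module $P'^c$ with $P'\oplus P'^c$ free. Descend its underlying module and approximate its Frobenius. After raising the level, we obtain a $\varphi$-module $P_0$ over $A$ such that $\tilde P'=P'\oplus(P_0\otimes\cN'_m)$ is free. Put $\tilde M=M\oplus P_0$ on the annuli.

Let $e$ be a basis of $\tilde P'$, with $\varphi(e)=e\Phi$. Raise the level so that $u^a\Phi^{\pm1}$ are integral with $2a<m$. This inequality survives applying $\varphi^n$, which multiplies both $a$ and $m$ by $p^n$. Approximating $e$ and $\Phi$, we may therefore assume that $\tilde M\otimes\cC_{m,pm}$ has a basis $e_1$ with two properties. First, over $A'$, it differs from $e$ by an integral matrix congruent to $1$ modulo $p$. Second, its Frobenius matrix is $(1+pZ)\Phi_0$, with $Z$ and $\Phi_0$ as in Lemma~\ref{Basis}. By that lemma, the basis $e_2=e_1G$ has Frobenius matrix $\Phi_2=H\Phi_0$. So $e_2$ spans a free $\varphi$-module $\tilde P$ over $A$.

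Over $A'$, write $e_2=eY$. The matrices $Y^{\pm1}$ are integral, and
\[ Y=\Phi\varphi(Y)\Phi_2^{-1},\qquad Y^{-1}=\Phi_2\varphi(Y^{-1})\Phi^{-1}. \]
By Lemma~\ref{Contract}(2), $Y$ is an invertible matrix over $\cN'_m$. Hence $\tilde P\otimes\cN'_m=\tilde P'$.

Now apply Proposition~\ref{Square} to $\mathrm{End}(\tilde P)$. As $R\Gamma_{\cC'}$ has no cohomology in negative degrees, taking $H^0$ gives a fibre product of rings. So the projectors of $\tilde M$ onto $M$ and of $\tilde P'$ onto $P'$ come from an idempotent of $\pi_0\tilde P$ that commutes with $\varphi$. Its image defines $P$.
\end{proof}

\subsection{Proof of the local classification}\label{ss:localproof}

\begin{proof}[Proof of Theorem~\ref{Local}]
Every bounded prism has a flat cover lying over $(\Z_p[[u]],(u-p))$ by \cite[Example 2.6]{BS2}. Both categories satisfy flat descent; for $\Z_p$-structures, note that a flat cover of $A$ gives a v-cover of $A_\eta$. So we may keep the assumption of \S\ref{ss:discs}. By Example~\ref{Perfect}, we must show that
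\[ \Van(A)\longrightarrow\mathrm{Vect}^\varphi(\cD_1)\times_{\mathrm{Vect}^\varphi(\cD'_1)}\Van(A') \]
is an equivalence, where $\mathrm{Vect}^\varphi$ denotes $F$-crystals.

Let $\cM\in\Van(A)$, and choose $j\ge0$ with $\varphi(\cM)\subset d^{-j}\cM$. Let $R\Gamma_U$ and $R\Gamma_{\cD}$ be the cohomology of the complex $1-\varphi:\cM\to d^{-j}\cM$ on $U$ and on $\cD_{pm}$. Their $H^0$ are the $\varphi$-invariant sections. Apply Lemma~\ref{Glue} with the cover $(\cD_{pm},\cN_m)$ to the source, and with the cover $(\cD_{pm},\cN_{pm})$ to the target. This gives $R\Gamma_U=R\Gamma_{\cD}\times_{R\Gamma_{\cC}}R\Gamma_{\cN}$, and likewise over $A'$. For $m\gg0$, Proposition~\ref{Square} now yields
\[ R\Gamma_U=R\Gamma_{\cD}\times_{R\Gamma_{\cD'}}R\Gamma_{U'}. \]
All four terms lie in degrees $\ge0$, so the same holds on $H^0$. Applied to internal Homs, this is full faithfulness.

Next, let $(M,\cM')$ be an object of the target. Apply Proposition~\ref{Descend} to $P'=\cM'|_{\cN'_m}$, and glue the resulting $P$ to $M\otimes\cD_{pm}$. We get a vector bundle $\cM$ on $U$. The Frobenius maps on $\cD_{pm}$ and $\cN_{pm}$ agree over $\pi_0\cC_{pm,pm}$, so they come from a map $\varphi^*\cM\to d^{-j}\cM$. It is an isomorphism away from $V(d)$ by the last claim of Lemma~\ref{Glue}. By construction, $\cM$ maps to $(M,\cM')$.
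\end{proof}

Taking the limit over $X_\Prism$, and using v-descent on $X_\eta$, gives the following.

\begin{corollary}\label{AnyX}
For every $p$-adic formal scheme $X$, the category $\Van(X_\Prism)$ is equivalent to the category of $F$-crystals over $(X_\Prism,\cD)$ with a $\Z_p$-structure.
\end{corollary}

\section{$F$-isocrystals via the prismatic site}\label{sec:isoc}

We now translate $F$-crystals over $\cD$ into isocrystals with a lattice. Call an $F$-crystal $E$ over $\cD$ \emph{unit} if its Frobenius is an isomorphism $\varphi^*E\simeq E$. By an \emph{$F$-isocrystal on $X_{p=0}$} we mean a unit $F$-crystal on the subcategory of crystalline prisms $(A,(p))\in X_\Prism$; for these, $\cD(A)=A[1/p]$. The comparison of the two notions needs care because $A\la I/p\ra$ may have unbounded $p$-torsion.

\begin{notation}[Witt vectors]\label{Witt}
Let $B$ be a $p$-complete ring. Then $W(B)$ is a $p$-complete $\delta$-ring, with Frobenius $F$, Verschiebung $V$ and projection $w_0:W(B)\to B$. We use the following standard facts.
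\begin{enumerate}
\item The map $w_0$ detects units, and $F$ induces a map $B/p\to W(B)/p$. A ring map from a $\delta$-ring to $B$ lifts uniquely to a $\delta$-map $\iota$ to $W(B)$.
\item We have $[p^2]\in pW(\Z_p)$, and hence $W(p^{2j}B)\subset p^jW(B)$.
\item If $B$ is $p$-torsionfree, then $(w_0,F):W(B)\to B\times W(B)$ is injective. Its image contains $pB\times pW(B)$, as one sees from the elements $[b](p-V(1))$ and $V(w)$. For $b\in pB$, we write $\{b\}$ for the preimage of $(b,0)$.
\item In any $\delta$-ring, $\varphi^c$ kills the $p^c$-torsion. Indeed, applying $\delta$ to $p^cx=0$ gives $p^{c-1}\varphi(x)=0$.
\end{enumerate}
\end{notation}

\begin{proposition}\label{Isoc}
Suppose that $X$ is admissible, or is $\Z_p$-flat and quasi-syntomic. Then restriction identifies unit $F$-crystals over $(X_\Prism,\cD)$ with $F$-isocrystals on $X_{p=0}$. For admissible $X$, both are equivalent to convergent $F$-isocrystals on $X_k$ over $K_0$.
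\end{proposition}

\begin{proof}
In the quasi-syntomic case, descent reduces us to $X=\Spf(R)$ with $R$ quasiregular semiperfectoid and $p$-torsionfree. By \cite[Construction 6.2]{BS2}, there are natural maps in both directions between $\Prism_R\la I/p\ra$ and $\Prism_{R/p}$ whose composites are Frobenius. So the two rings have the same unit $F$-crystals after inverting $p$.

In the admissible case, we may assume that $X=\Spf(R)$ with $R=\cO_0\la x_1,\dots,x_n\ra/(f_1,\dots,f_r)$.

\emph{Step 1: Enlargements.} An \emph{enlargement} is a $p$-complete ring $B$ with a map $z:R\to B/p$. It is canonically an $\cO_0$-algebra. By \cite[\S2]{Og}, a convergent $F$-isocrystal $E$ is a crystal of finite projective $B[1/p]$-modules on the flat enlargements that are topologically of finite type, with isomorphisms $E(B,\Frob\circ z)\simeq E(B,z)$. Flatness may be dropped, since $p$ is inverted. Every enlargement is the filtered colimit of those topologically of finite type that map to it. So $E$ extends uniquely to a crystal on all enlargements, and also to a crystal on the $p$-torsionfree ones. In particular, $A\mapsto E(A\la I/p\ra)$ is a unit $F$-crystal over $\cD$.

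A crystalline prism over $X$ is a $p$-torsionfree enlargement. Conversely, a $p$-torsionfree enlargement $(B,z)$ gives the crystalline prism $(W(B),F\circ z)$, and we can base change along $w_0$. These two operations on crystals compose to Frobenius pullback in either order. For one order, use the map of enlargements $w_0:W(B)\to(B,\Frob\circ z)$. For the other, use the map of prisms $F\iota:A\to W(A)$, which satisfies $w_0F\iota=\varphi$. Hence convergent $F$-isocrystals are equivalent to $F$-isocrystals on $X_{p=0}$. It remains to show that restriction to crystalline prisms is fully faithful on unit $F$-crystals.

\emph{Step 2: Removing torsion.} Let $p^c$ kill the $p$-power torsion of the noetherian enlargement $B_0=\cO_0\la x,y\ra/(f_j-py_j)_j$. For any enlargement $(B,z)$, there is a map of enlargements $B_0\to W(B)$. Its composite with $w_0F^c$ kills the torsion, by Notation~\ref{Witt}(4). So $(B,\Frob^{c+1}\circ z)$ receives a map from a $p$-torsionfree enlargement. To any such source, adjoin one variable for each element of $B$, invert the variables indexed by units, and $p$-complete. The result is a $p$-torsionfree enlargement $\tilde B$ with a map to $(B,\Frob^{c+1}\circ z)$ that is surjective, and surjective on units.

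\emph{Step 3: A fibre product of prisms.} Let $A\in X_\Prism$ and $B=A\la I/p\ra$, and choose $\tilde B$ as above. Consider the $\delta$-maps
\[ g=F^{c+2}\iota:A\to W(B),\qquad \pi:W(\tilde B)\to W(B). \]
Since $d\in pB$ and $\delta(d)$ is a unit, we have $g(d)=pv$ for a unit $v$. Both prisms induce the same map $R\to W(B)/p$. Lift $v$ to a unit $\tilde v$, and put
\[ A^\sharp=\{(a,w)\in A\times W(\tilde B)\mid Fg(a)=F\pi(w)\},\qquad d^\sharp=(d,p\tilde v). \]
This $\delta$-ring is $(p,d^\sharp)$-complete, and $d^\sharp$ is a distinguished nonzerodivisor. The cokernel of $A^\sharp\to A\times W(\tilde B)$ embeds in $W(B)$, so its $d^\sharp$-torsion is killed by $p$. Hence $(A^\sharp,(d^\sharp))$ is a bounded prism. Its ideal is independent of $v$ and $\tilde v$, since $F$ kills $p$-torsion.

As $\pi$ is surjective, the images of an element of $R$ in $A/d$ and $W(\tilde B)/p$ have lifts $(a,w)$ with $g(a)=\pi(w)$. Two such pairs differ by $d^\sharp\cdot(a_1,w_1)$, where $g(a_1)-\pi(w_1)$ is killed by $p$, and therefore by $F$. Thus $(a_1,w_1)\in A^\sharp$, and we obtain a ring map $R\to A^\sharp/d^\sharp$. Both projections are then maps of prisms over $X$.

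\emph{Step 4: Extending sections.} Let $E$ be a unit $F$-crystal over $\cD$, and put $e=c+3$. Since $w_0Fg=\varphi^e$, the crystal property for $A^\sharp$ gives
\[ E(A)\simeq\varphi^{e*}E(A)\simeq E(W(\tilde B))\otimes_{w_0F\pi}B[1/p]. \]
So a section $s$ of $E$ on crystalline prisms defines an element $\kappa(s)\in E(A)$.

This element is independent of $\tilde B$. Given two choices, perform Step 3 inside $A\times W(\tilde B_1)\times W(\tilde B_2)$. The resulting prism maps to $A_1^\sharp$ and $A_2^\sharp$. It also maps to the analogous prism inside $W(\tilde B_1)\times W(\tilde B_2)$, which is crystalline, so $s$ is defined on it. The element $\kappa(s)$ is also functorial in $A$, because Step 2 lets us choose the rings $\tilde B$ compatibly with any given map of prisms.

Both composites of $\kappa$ with restriction equal $\varphi^e$; here we use that $A^\sharp$ is crystalline when $A$ is. So restriction is injective on $\varphi$-invariant sections. If $s$ is invariant, then $\kappa(s)$ and $\varphi\kappa(s)$ both restrict to $s$. Hence $\varphi^e$ carries both to $\kappa(s)$, and $\varphi\kappa(s)=\varphi^{e+1}\kappa(s)=\kappa(s)$. So restriction is bijective on invariant sections. Applying this to internal Homs finishes the proof.
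\end{proof}

A \emph{lattice} in a unit $F$-crystal $E$ is a crystal $\Lambda\subset E\otimes\BdR$ of finite projective $\BdR^+$-modules on $X_\Prism$ with $\Lambda[1/I]=E\otimes\BdR$. By Lemma~\ref{Discs} and Beauville--Laszlo gluing, it defines a modification $M(E,\Lambda)$ of $E$ along $I$. As $\varphi(d)$ is a unit in $\cD$, this is an $F$-crystal, and the construction has the inverse $M\mapsto(\varphi^*M,M^\wedge_I)$. We conclude:

\begin{corollary}\label{Triples}
For $X$ as in Proposition~\ref{Isoc}, the category $\Van(X_\Prism)$ is equivalent to the category of triples $(E,\Lambda,L)$, where $E$ is an $F$-isocrystal on $X_{p=0}$, $\Lambda$ is a lattice in $E$, and $L$ is a $\Z_p$-structure on $M(E,\Lambda)$.
\end{corollary}

On the Fargues--Fontaine curve, $\cE(M(E,\Lambda))$ is the modification of $\cE(E)$ by $\Lambda$ at the divisor of the untilt. In particular, $\Lambda=L\otimes\BdR^+$ on perfectoid spaces over $X_\eta$.

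\section{From lattices to filtrations}\label{sec:lattice}

In this section, $X$ is admissible and $X_\eta$ is smooth. We show that the lattices in Corollary~\ref{Triples} come from filtrations (Corollary~\ref{Filtered}). The main step is Lemma~\ref{HT}, which lets us test an equality of lattices on perfect prisms.

\begin{construction}[The lattice of a filtration]\label{FilLattice}
A convergent $F$-isocrystal $E$ gives a vector bundle with connection $E_\eta$ on $X_\eta$. A \emph{filtered $F$-isocrystal} is such an $E$ with a filtration of $E_\eta$ by subbundles that satisfies Griffiths transversality.

Suppose that $X=\Spf(R)$, and let $A\in X_\Prism$. By smoothness, $R[1/p]\to(A/I)[1/p]$ lifts to a continuous map $\lambda:R[1/p]\to\BdR^+(A)$. The crystal property identifies $E(A)\otimes\BdR^+(A)$ with $E_\eta\otimes_\lambda\BdR^+(A)$. Put
\[ \Lambda_{\Fil}(A)=\sum_i\Fil^iE_\eta\otimes_\lambda I^{-i}\BdR^+(A). \]
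By Taylor's formula and Griffiths transversality, this does not depend on $\lambda$, so it is a lattice in $E$. On the pro-\'etale site of $X_\eta$, it is $\Fil^0(E_\eta\otimes\cO\BdR)^{\nabla=0}$. In particular, the functor $(E,\Fil)\mapsto(E,\Lambda_{\Fil})$ is fully faithful by \cite[Theorem 7.6]{Sch}.
\end{construction}

\begin{notation}
Let $X=\Spf(R)$ with $R=\cO_0\la x_1,\dots,x_n\ra/(f_1,\dots,f_r)$. Let $\bar x\in R^n$ be the coordinates, and let $Df:R[1/p]^n\to R[1/p]^r$ be the Jacobian. By smoothness, its image $\mathfrak n$ is a direct summand. It is the normal bundle: after any base change, it consists of the vectors that satisfy all linear relations among the $f_j$. Choose a linear map $\rho$ such that $Df\circ\rho$ is a projector onto $\mathfrak n$, and choose $c_1\ge0$ such that $p^{c_1}\rho$ has entries in $R$.

Let $\cP_c$ be the category of prisms $A\in X_\Prism$ with a map from $(\Z_p[[u]],(u-p))$, such that $p^c$ kills the $p$-power torsion of $A/I$. Morphisms in $\cP_c$ preserve $u$.
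\end{notation}

\begin{lemma}[An identity theorem on the Hodge--Tate locus]\label{HT}
Let $c\ge2c_1+5$, and let $s$ be a section of a crystal of finite projective $(\cO_\Prism/I)[1/p]$-modules on $\cP_c$. If $s$ vanishes on perfect prisms, then $s=0$.
\end{lemma}

\begin{proof}
Put $\xi_0=[p]-p\in W(\Z_p)$. Then $\xi_0=V(\epsilon)$ for a unit $\epsilon$, so $\xi_0w=V(\epsilon F(w))$ for all $w$. Let $B$ be a $p$-torsionfree $p$-complete $R$-algebra. A \emph{Hodge--Tate point} over $B$ is a pair $h=(x,y)\in W(B)^n\times W(B)^r$ with
\[ w_0(x)=\bar x,\qquad f(x)=\xi_0y,\qquad w_0(y)\in\mathfrak n\otimes B[1/p]. \]
A \emph{neighbourhood} of $h$ consists of a prism $A\in\cP_c$, a lift $x_A\in A^n$ of $\bar x$, and a map of $\delta$-$\cO_0$-algebras $A\to W(B)$ that sends $(u,x_A,f(x_A)/d)$ to $([p],x,y)$. We write $s(h)=0$ if $s(A)$ vanishes after base change along the induced map $A/I\to B$.

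Every $A\in\cP_c$ is a neighbourhood of a Hodge--Tate point $h_A$ over the $p$-torsionfree quotient $B_A$ of $A/I$: choose any $x_A$, and use $\iota:A\to W(B_A)$. The vector $f(x_A)/d$ satisfies the linear relations among the $f_j$ because $d$ is a nonzerodivisor. Our task is to show that $s(h_A)=0$.

\emph{Step 1: The condition $s(h)=0$ is well defined.} Let $A_1$ and $A_2$ be neighbourhoods of $h$, and put $A_3=A_1\times_{W(B)}A_2$. The cokernel of $A_3\to A_1\times A_2$ embeds in $W(B)$. So the kernel of $A_3/d\to A_1/d\times A_2/d$ is $p$-torsionfree. Hence $A_3$ is a neighbourhood of $h$ in $\cP_c$ that maps to both, and the condition does not depend on the neighbourhood.

Next we construct a neighbourhood. In $B\la\tau\ra$, put $t=p^{2c_1+4}\tau$. In $A=W(B\la\tau\ra)$, put $u=[p+t]$ and $d=u-p$. Then $w_0(d)=t$, and $F(d)\equiv F(\xi_0)=p\epsilon$ modulo $p^2$. So $d$ is a nonzerodivisor, and $A/d$ is an extension of $B\la\tau\ra/t$ by $A/p$. Its torsion is therefore killed by $p^c$. Put $x_A=x+\{t\rho(w_0y)\}$. By Taylor's formula,
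\[ w_0f(x_A)/t\in w_0(y)+p\tau B\la\tau\ra^r,\qquad Ff(x_A)/F(d)=F(y)F(\xi_0)/F(d)\in F(y)+pA^r . \]
By Notation~\ref{Witt}(3), $f(x_A)$ is divisible by $d$. So $x_A$ defines a map $R\to A/d$, and setting $\tau=0$ makes $A$ a neighbourhood of $h$.

It follows that the condition $s(h)=0$ is preserved by any base change $B\to B'$, and is detected by an injective one. Moreover, for $v\in W(B)^n$, put
\[ h^v=\big(x+\xi_0v,\ y+\Delta f(x,\xi_0,v)\big),\qquad\text{where }\ \Delta f(x,\xi,v)=\frac{f(x+\xi v)-f(x)}{\xi}\in\cO_0\la x,\xi,v\ra^r . \]
The prism just constructed is also a neighbourhood of $h^v$, with the lift $x_A+dv$. So $s(h)=0$ if and only if $s(h^v)=0$.

\emph{Step 2: If $h=(x,y)$ and $h'=(x',y')$ are Hodge--Tate points over $B$ and $s(h')=0$, then $s(h)=0$.} The difference $x'-x$ lies in the image of $V$. The Frobenius of the Witt scheme is faithfully flat. So after a $p$-completely faithfully flat extension of $B$, we have $x'-x=\xi_0v$ for some $v$. Replacing $h$ by $h^v$, we may assume that $x=x'$. Then $z=y-y'$ is killed by $\xi_0$, so $F(z)=0$.

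Consider the Hodge--Tate point $h_\sigma=(x',y'+[\sigma]z)$ over $B\la\sigma\ra$. Its base change along the injective map $\sigma\mapsto p^{c_1+1}\sigma$ equals $(h')^{v'}$, where $v'=\{p^{c_1+1}\sigma\rho(w_0z)\}$. To check this, apply $w_0$ and $F$, and note that $w_0\Delta f(x',\xi_0,v')=Df(w_0v')$ and $F(v')=0$. Hence $s(h_\sigma)=0$. Setting $\sigma=1$ gives $s(h)=0$.

\emph{Step 3: There is a Hodge--Tate point $h'$ with $s(h')=0$ over a finite $R$-algebra $R'$ such that $R'[1/p]$ is faithfully finite \'etale over $R[1/p]$.} Choose a filtered system of faithfully finite \'etale covers of $R[1/p]$, with rings of power-bounded elements $R_i$, such that the completion $S$ of $\bigcup R_i$ is perfectoid and contains $p^{1/p^\infty}$ \cite[\S3.6]{KL}. The perfect prism $A_{\mathrm{inf}}(S)$ gives a Hodge--Tate point $\tilde h=(\tilde x,\tilde y)$ over $S$ with $s(\tilde h)=0$.

Modulo any power of $p$, an element of $A_{\mathrm{inf}}(S)$ is a finite sum $\sum p^j[a_j]$, whose image in $W(S)$ is $\sum p^j[a_j^\sharp]$. By Notation~\ref{Witt}(2), for large $i$ there are vectors $x',y'$ over $W(R_i)$ that are congruent to $\tilde x,\tilde y$ modulo $p^{c_1+1}W(S)$. Note that $R_i=S\cap R_i[1/p]$. So by adding $p$ times Teichm\"uller elements, we can arrange that $w_0(x')=\bar x$ and, using the projector $Df\circ\rho$, that $w_0(y')\in\mathfrak n\otimes R_i[1/p]$. The error $f(x')-\xi_0y'$ is now killed by $w_0$, and its entries lie in $W(R_i)\cap pW(S)=pW(R_i)$. So it has the form $pV(w)=\xi_0V(w/\epsilon)$. Thus $h'=(x',y'+V(w/\epsilon))$ is a Hodge--Tate point over $R'=R_i$. By Step 2, $s(h')=0$ holds over $S$, and hence over $R'$.

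Finally, let $A\in\cP_c$, and let $B$ be the image of $B_A\otimes_RR'$ in $B_A\otimes_RR'[1/p]$. It is a finitely generated $B_A$-submodule of a finite projective $B_A[1/p]$-module, so it is $p$-complete. It contains $B_A$. Step 2, applied to $h_A$ and $h'$ over $B$, gives $s(h_A)=0$.
\end{proof}

\begin{proposition}\label{Rigid}
Two lattices $\Lambda,\Lambda'$ in $E$ that agree on all perfect prisms in $X_\Prism$ are equal.
\end{proposition}

\begin{proof}
By descent and symmetry, it suffices to show that $\Lambda\subset\Lambda'$ on $\cP_c$, for $X$ affine and $c$ large. The category $\cP_c$ is closed under countable products. So there is a single $j\ge0$ such that $\Lambda\subset I^{-j}\Lambda'$ on all of $\cP_c$. If $j>0$, the inclusion gives a section of $\mathcal{H}om(\Lambda,I^{-j}\Lambda')/I$ that vanishes on perfect prisms. This section is zero by Lemma~\ref{HT}, so we can lower $j$ by one.
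\end{proof}

We shall use the following theorem of Liu--Zhu (\cite[Theorem 3.9]{LZ}; see also \cite[\S3.2]{DLLZ}).
\begin{itemize}
\item[$(*)$] Let $L$ be a $\Z_p$-local system on $X_\eta$ with a horizontal isomorphism $L\otimes\cO\BdR\simeq E_\eta\otimes\cO\BdR$. Then $L$ is de Rham and $D_{\mathrm{dR}}(L)=E_\eta$. Thus $E_\eta$ has a Griffiths transversal filtration by subbundles such that $L\otimes\BdR^+=\Fil^0(E_\eta\otimes\cO\BdR)^{\nabla=0}$.
\end{itemize}

\begin{corollary}\label{Filtered}
For every triple $(E,\Lambda,L)$ as in Corollary~\ref{Triples}, we have $\Lambda=\Lambda_{\Fil}$ for a unique filtration.
\end{corollary}

\begin{proof}
On perfectoid spaces over $X_\eta$ we have $\Lambda=L\otimes\BdR^+$, so $(*)$ applies. It gives a filtration with $\Lambda=\Lambda_{\Fil}$ on the pro-\'etale site. By v-descent, the equality holds on all perfect prisms. Now apply Proposition~\ref{Rigid}.
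\end{proof}

\section{Crystalline local systems: proof of the main theorem}

It remains to compare $\Z_p$-structures with Faltings' notion of association, and to recover the isocrystal from the local system when $X$ is normal. For a perfectoid ring $S^+$, we give $A_{\mathrm{inf}}(S^+)$ the ideal $I=\ker\theta$. If $S^+$ contains $\mu_{p^\infty}$, we write $\mu=[\varepsilon]-1\in I$, so that $B_{\crys}(S^+)=A_{\crys}(S^+)[1/\mu]$.

\begin{definition}[Crystalline local systems, cf.\ {\cite[\S2]{GR}, \cite[Definition 4.4]{GY}}]\label{CrysDef}
Let $X$ be admissible. A $\Z_p$-local system $L$ on $X_\eta$ is \emph{crystalline} if there are a convergent $F$-isocrystal $E$ on $X_k$ and a $\varphi$-equivariant isomorphism $L\otimes\mathbb{B}_{\crys}\simeq E(\mathbb{A}_{\crys})[1/\mu]$ on the pro-\'etale site of $X_\eta$.
\end{definition}

The next lemma is the argument of \cite[Lemma 4.26]{BMS1} in families.

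\begin{lemma}\label{Mu}
Let $(S,S^+)$ be a perfectoid Huber pair over $\Q_p(\mu_{p^\infty})$, and put $A=A_{\mathrm{inf}}(S^+)$. If $\cM\in\Van(A)$ has constant \'etale realization $L$, then $\cM[1/\mu]=L\otimes A[1/\mu]$.
\end{lemma}

\begin{proof}
By duality, it suffices to show that $L\subset\cM[1/\mu]$. Multiplying $\cM$ by a negative power of $\varphi^{-1}(\mu)$, we may assume that $\varphi^{-1}$ preserves $M_0=H^0(U,\cM)$, where $U=\Spec(A)-V(p,I)$. Dualizing a presentation of $\cM^\vee$ exhibits $M_0$ as the kernel of a map $A^n\to A^{n'}$. Let $\ell\in L\subset W(S^\flat)^n$, let $j\geq1$, and let $\varpi\in S^\flat$ be a pseudouniformizer. Modulo $p^j$, we have $[\varpi]^a\ell\in M_0$ for some $a$. Applying $\varphi^{-i}$ gives $[\varpi]^{a/p^i}\ell\in M_0$ modulo $p^j$, for all $i$. Hence $\ell\in W(S^{\flat\circ})^n$. As $\mu\in W(S^{\flat\circ\circ})$, we get $\mu\ell\in A^n$, and so $\mu\ell\in M_0$.
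\end{proof}

\begin{theorem}[The main theorem]\label{Main}
Let $X$ be an admissible formal scheme with smooth generic fibre.
\begin{enumerate}
\item The category $\Van(X_\Prism)$ is equivalent to the category of triples $(E,\Fil,L)$, where $(E,\Fil)$ is a filtered $F$-isocrystal and $L$ is a $\Z_p$-structure on $M(E,\Lambda_{\Fil})$. The functor $T$ sends such a triple to $L$.
\item The essential image of $T$ is $\Loc^{\crys}_{\Z_p}(X)$.
\item If $X$ is normal, then $T$ is fully faithful.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of (1) and (2)]
Part (1) combines Corollary~\ref{Triples}, Construction~\ref{FilLattice} and Corollary~\ref{Filtered}.

Let $\cM$ correspond to $(E,\Fil,L)$. For $A$ as in Lemma~\ref{Mu}, we get a functorial $\varphi$-equivariant isomorphism $L\otimes\cD(A)[1/\mu]\simeq E(A)[1/\mu]$. Since $\varphi(A\la I/p\ra)\subset A_{\crys}(S^+)\subset A\la I/p\ra$, pulling back along $\varphi$ shows that $L$ is crystalline.

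Conversely, let $L$ be crystalline, with isocrystal $E$. The isomorphism of Definition~\ref{CrysDef} exhibits $L\otimes\cO$ as the modification of $\cE(E)$ by the lattice $L\otimes\BdR^+$. By $(*)$, this lattice is $\Lambda_{\Fil}$ for a filtration on $E_\eta$. So $L\otimes\cO\simeq\cE(M(E,\Lambda_{\Fil}))$ on the pro-\'etale site, and hence on the v-site by descent. Thus $L$ is a $\Z_p$-structure.
\end{proof}

\begin{proof}[Proof of (3)]
Passing to internal Homs, we fix a triple $(E,\Fil,L)$ and a section $\ell$ of $L$. It gives a horizontal section $\sigma$ of $\Fil^0E_\eta=\Fil^0D_{\mathrm{dR}}(L)$. We must show that $\sigma$ comes from a unique $\varphi$-invariant section of $E$. We may assume that $X$ is closed in the formal affine space $\mathbf{A}$ over $\cO_0$. Then $E$ is a vector bundle with connection on the tube $Y\subset\mathbf{A}_\eta$ of $X_k$.

We first work near a closed point $x\in X_k$. Let $\kappa$ be its residue field, and let $X_x\subset X_\eta$ and $Y_x\subset Y$ be its tubes. On $Y_x$, the isocrystal is constant, with fibre a vector space $E_x$ over $W(\kappa)[1/p]$. The ring $\widehat\cO_{X,x}$ is flat and normal. By \cite[Theorem 7.4.1]{dJ}, it is the ring of functions on $X_x$ that are bounded by $1$. In particular, $X_x$ is nonempty and connected.

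The coordinates of $\sigma|_{X_x}$ in a basis of $E_x$ have zero differential. So they generate a finite field extension $K'$ of $W(\kappa)[1/p]$. It is totally ramified, because $\cO_{K'}\subset\widehat\cO_{X,x}$. On the other hand, at a classical point of $X_x$, the section $\ell$ is an invariant vector of a crystalline representation. So the value of $\sigma$ there lies in $D_{\crys}^{\varphi=1}$, and $D_{\crys}$ is an unramified extension of scalars of $E_x$. Hence $K'$ is also unramified. We conclude that $\sigma|_{X_x}$ is the constant section given by a unique $s_x\in E_x^{\varphi=1}$. This already proves uniqueness.

To glue the $s_x$, let $Y'$ be the tube of the diagonal copy of $X_k$ in $X\times\mathbf{A}$. The projection $q:Y'\to Y$ is smooth. It is also surjective on adic spaces. Indeed, a point $\Spa(C,C^+)\to Y$, with $C$ algebraically closed, reduces to a point of $X_k$ over the residue field of $C$. By flatness, this lifts to an $\cO_C$-point of $X$. Its coordinates lie in $C^+$, since that can be tested modulo the maximal ideal of $\cO_C$. As $q$ is open, every affinoid in $Y$ is the image of a quasi-compact open subset of $Y'$.

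By the crystal property, $\sigma$ pulls back to a section of $q^*E$, and this section equals $q^*s_x$ over each $Y_x$. Its two pullbacks to the smooth space $Y'\times_YY'$ agree at all classical points, so they agree. By faithfully flat descent, it comes from a section $s$ of $E$ on $Y$. This section restricts to $s_x$ on each $Y_x$. It is therefore horizontal and $\varphi$-invariant, and it induces $\sigma$.
\end{proof}

\section{Two counterexamples}

We finish by showing that neither hypothesis of Theorem~\ref{MainIntro} can be omitted. Here $K=\Q_p$.

\begin{example}[Fullness fails without normality]\label{NonNormal}
Let $X=\Spf(\Z_p\times_{\mathbf{F}_p}\Z_p)$. The special fibre has one point, so by Theorem~\ref{Main}(1) the unit object of $\Van(X_\Prism)$ has endomorphism ring $\Z_p$. The generic fibre has two points, so its \'etale realization has endomorphism ring $\Z_p^2$.
\end{example}

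The second example uses a torsion differential on the cone over the twisted cubic. Local systems do not detect it, but prismatic crystals do.

\begin{theorem}[Essential surjectivity fails for a singular generic fibre]\label{Counter}
Put $z_i=a^{3-i}b^i$ and $X=\Spf\,\Z_p\la z_0,z_1,z_2,z_3\ra$. There is a crystalline local system of rank $4$ on $X_\eta$ that is not the \'etale realization of an object of $\Van(X_\Prism)$.
\end{theorem}

\begin{proof}
Let $D$ be the constant $F$-isocrystal with basis $e_0,e_1,e_2,e_3$, on which $\varphi$ acts by $p^2,p,p,1$. Filter $D\otimes\cO_{X_\eta}=\Fil^0$ by
\[ v=e_0+z_2e_1+z_3e_2+z_0z_3e_3,\qquad\Fil^1=\la v,\ e_1+3z_1e_3,\ e_2-z_0e_3\ra,\qquad\Fil^2=\la v\ra,\qquad \Fil^3=0 . \]
Write $\partial$ for the differential. On $\tilde X=\Spf\,\Z_p\la a,b\ra$ we have
\[ \partial(z_0z_3)=3z_1\partial z_2-z_0\partial z_3 . \]
So the pullback of the filtration to $\tilde X_\eta$ is Griffiths transversal. Its lattice on the v-site of $\tilde X_\eta$ is invariant under $\mu_3$. The maps $\tilde X_\eta\to X_\eta$ and $\mu_3\times\tilde X_\eta\to\tilde X_\eta\times_{X_\eta}\tilde X_\eta$ are v-covers, so the lattice descends to the v-site of $X_\eta$.

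On each graded piece of the flag $\la e_3\ra\subset\la e_1,e_2,e_3\ra\subset D$, the slope equals the unique jump of the filtration. So the corresponding modification of $\cE(D)$ comes from a $\Q_p$-local system that is a successive extension of Tate twists. It has a lattice $L$, since $X_\eta$ is affinoid. Sections of $\cO(j)$ on the Fargues--Fontaine curve lie in $B_{\crys}^+$, so $L$ is crystalline, with isocrystal $D$.

Suppose that $L=T(\cM)$. Pull $\cM$ back to the node $Z=\Spf\,\Z_p\la x,y\ra/(xy)$ along $(z_0,z_1,z_2,z_3)=(px,0,0,py)$, and let $(E,\Lambda,L)$ be the triple given by Corollary~\ref{Triples}. The special fibre of $Z$ maps to the origin, so $E$ is constant. On each axis of $Z$, Theorem~\ref{Main} identifies $(E,\Lambda)$ with $(D,\Lambda_{\Fil})$. The two identifications agree at the origin, so they come from a single isomorphism $E\simeq D$.

Consider the prism $A=\Z_p[[u]]\la x,y\ra/(xy)$ over $Z$, with $d=u-p$ and $\delta(u)=\delta(x)=\delta(y)=0$. Then $\BdR^+(A)=\cO(Z_\eta)[[d]]$, and lattices over this ring are determined on the two axes. So $\Lambda(A)$ has the basis
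\[ d^{-2}(e_0+pye_2),\qquad d^{-1}e_1,\qquad d^{-1}(e_2-pxe_3),\qquad e_3 . \]

Let $\Omega$ be the quotient of $\widehat\Omega^1_{A/\Z_p[[u]]}$ by the submodule generated by $x\partial x$ and $y\partial y$. It is free over $\Z_p[[u]]$ with basis $\partial x,\partial y,x\partial y$. The square-zero extension $A\oplus\Omega$, with Frobenius equal to zero on $\Omega$, is a bounded prism over $Z$. The derivation $\partial:A\to\Omega$ kills $\varphi(A)$. So both $g\mapsto(g,0)$ and $g\mapsto(g,d\cdot\partial g)$ are maps $A\to A\oplus\Omega$ of prisms over $Z$. Since $\Lambda$ is a crystal, $d\cdot\partial$ must carry $\Lambda(A)$ into $\Lambda(A)\otimes_A\Omega$. However,
\[ d\cdot\partial\big(d^{-2}(e_0+pye_2)\big)=d^{-1}(e_2-pxe_3)\otimes p\,\partial y+d^{-1}e_3\otimes p^2x\,\partial y , \]
and the last term does not lie in $\Lambda(A)\otimes_A\Omega$. This is a contradiction.
\end{proof}

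\end{document}
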